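\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[british]{babel}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\OO}{\mathscr O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CJ}{\mathcal J}
\newcommand{\FX}{\mathfrak X}
\newcommand{\FT}{\mathfrak T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\HH}{\mathrm H}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
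\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Fitt}{Fitt}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conventions}{Conventions}

\title{Murphy's law for hyperquot schemes on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that nested Hilbert schemes of points on the affine \emph{plane} satisfy Murphy's law up to nilpotents: every reduced singularity of finite type over $\BZ$ occurs, up to a smooth factor, on the reduction of one of them. The same holds for hyperquot schemes of points in every rank. As an application, every variety over $\overline{\BQ}$ is stably birational to an irreducible component of such a scheme, and in every positive characteristic there are flags of finite planar schemes which do not lift to characteristic $0$.
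\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Fix an integer $N\geqslant1$ and a nondecreasing sequence $\bn=(n_1,\ldots,n_l)$. The \emph{hyperquot scheme of points}
\[
\Quot^{\bn}_{\BA^2}(\OO^N)
\]
parametrises chains $\OO^N\supset\CJ_1\supset\cdots\supset\CJ_l$ on the plane in which $\CJ_i$ has colength $n_i$. It is defined over $\BZ$. For $N=1$ it is the \emph{nested Hilbert scheme} $\Hilb^{\bn}(\BA^2)$.

Monavari--Pavia--Ricolfi \cite{MPR} construct derived enhancements of hyperquot schemes, and obtain from them an explicit obstruction theory. It is natural to ask which spaces these obstructions actually cut out. For points on a smooth surface one might hope for a restrictive answer. By Fogarty's theorem \cite{Fogarty}, $\Hilb^n(\BA^2)$ is smooth over $\BZ$, with irreducible rational fibres. Each member of a flag is therefore unobstructed, and only a linear chain of inclusions relates them.

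We show that, once nilpotents and free parameters are disregarded, there is no restriction at all.

\subsection{Main results}
Call a morphism $W\to X$ \emph{stably open} if it is an open immersion $W\hookrightarrow X\times\BA^e$ followed by the projection. For pointed schemes locally of finite type over $\BZ$, write
\[
(X,x)\approx(Y,y)
\]
if some pointed scheme $(W,w)$ admits stably open morphisms to both $(X_\red,x)$ and $(Y_\red,y)$. This is an equivalence relation, as one sees by taking fibre products. It implies that $X_\red$ and $Y_\red$ have the same singularity type in the sense of Vakil \cite{Vakil}, and it also remembers stable birational types.

\subsubsection{Murphy's law}
The main result is the following.

\begin{thm}[Theorem \ref{thm:murphy}]\label{A}
Let $X$ be a scheme of finite type over $\BZ$, let $x\in X$ and let $N\geqslant1$. There are a sequence $\bn$ and a point $z\in\Quot^{\bn}_{\BA^2}(\OO^N)$ such that
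\[
(X,x)\approx\bigl(\Quot^{\bn}_{\BA^2}(\OO^N),z\bigr).
\]
\end{thm}

For $N=1$ this has two immediate consequences (Corollary \ref{cor:main}). Every variety over $\overline\BQ$ is stably birational to a component of a nested Hilbert scheme of the plane. And for every prime $p$, some $\Hilb^{\bn}(\BA^2_\BZ)$ has a component which lies entirely in characteristic $p$.

The proof starts with hyperquot schemes of \emph{one-dimensional} quotients. On a suitable iterated blowup of the plane, a chain of elementary modifications along exceptional curves can store a configuration of points of $\BP^2$, and can force any chosen triple of them to be collinear (Proposition \ref{prop:matroid}). By Mn\"ev's theorem these hyperquot schemes are universal. It remains to contract the exceptional curves without changing the singularities, which is the purpose of the next two results.

\subsubsection{Rigid flags}
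Let $\mm=(x,y)\subset\Bbbk[[x,y]]$. The cokernel of a general $a\times2a$ matrix with entries in $\mm^d$ has Hilbert function $(a,2a,\ldots,da,\ldots,2a,a)$. We call such modules \emph{triangular of type} $(a,d)$, cf.~Definition \ref{def:triangular}. On their own they can be smoothed. A general flag prevents this.

\begin{thm}[Theorem \ref{thm:rigid}]\label{B}
Let $d$ be large with respect to $a$. Consider a general triangular module of type $(a,d)$, with a general complete flag refining its $\mm$-adic filtration. Then every nearby flagged module on $\BA^2_\BZ$ is supported at one point and is triangular of type $(a,d)$, and its flag refines the adic filtration at that point.
\end{thm}

The proof is a dimension count, valid in all characteristics. A nearby module which is not triangular loses at least a fixed multiple of $d$ parameters for its flags, and gains only $o(d)$ parameters of its own.

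\subsubsection{Blowing down}
Let $S\to B$ be a family of smooth projective surfaces. Put $B'=S$, and let $S'\to B'$ be the blowup of $S\times_BS$ along the diagonal. This is the family of all one-point blowups of the fibres of $S\to B$.

\begin{thm}[Theorem \ref{thm:blowdown}]\label{C}
Every point of a relative hyperquot scheme of torsion quotients of $\OO^N$ on $S'/B'$ is equivalent, under $\approx$, to a point of such a scheme on $S/B$. The supports of the two quotients agree away from the centre of the blowup.
\end{thm}

Pushing forward a large twist of a sheaf $\CJ$ on the blowup gives a sheaf with far more deformations than $\CJ$. We replace it by two subsheaves whose quotient is triangular, and we insert a flag between them. By Theorem \ref{B}, the deformations which survive are exactly those coming from the blowup, apart from free parameters.

\subsection{Amplifications}
Over an algebraically closed field, the completed local ring of a hyperquot scheme of points depends only on the formal neighbourhood of the support. Hence the singularities of Theorem \ref{A} also occur for every nonzero locally free sheaf on every smooth quasiprojective surface. By Lemma \ref{lem:rank}, Theorem \ref{A} holds as well for the commuting schemes of parabolic subalgebras of $\mathfrak{gl}_n$.

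The method has two limitations. Theorem \ref{B} is set-theoretic, so we do not control nilpotents. Also, the number of steps in $\bn$ depends on $(X,x)$ and is very large.

\subsection{Relation to existing literature}
Cheah \cite{Cheah} classified the smooth nested Hilbert schemes. On surfaces, reducible examples were found by Ryan--Taylor \cite{RT} and Ramkumar--Sammartano \cite{RS}, and generically nonreduced components by Giovenzana--Giovenzana--Graffeo--Lella \cite{GGGL}. See \cite{FGLR,GL} for recent work, and \cite{JKMRS} for the purity of unnested Quot schemes on surfaces. To our knowledge, neither an irrational component nor a nonliftable flag had been exhibited in dimension $2$.

Murphy's law was formulated by Vakil \cite{Vakil}. For Hilbert schemes of points, Jelisiejew \cite{Jelisiejew} proved it up to retraction on $\BA^{16}$, and deduced the existence of nonliftable finite schemes. Farkas--Pandharipande--Sammartano \cite{FPS} found irrational components on $\BA^n$ for $n\geqslant12$.

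Several ingredients are borrowed. The plan of rigidifying an object until only the intended deformations remain follows \cite{Jelisiejew}, where extra variables are used in place of flags. The link with parabolic commuting schemes appears in Bulois--Evain \cite{BuEv}. That flags in graded pieces give very large families of commuting triangular matrices goes back to Higman \cite{Higman}. Lemma \ref{lem:flags} adapts Spaltenstein's argument \cite{Spaltenstein} to a sequence of operators. Lemma \ref{lem:strata} is the analogue for modules of the dimension formula for Hilbert--Samuel strata \cite{Iarrobino}, and Lemma \ref{lem:narrow} uses the generic kernel of Carlson--Friedlander--Suslin \cite{CFS}. The passage between a surface and its blowup is in the spirit of Zariski's contracted ideals \cite[App.~5]{ZS}.

\subsection{Organisation of contents}
Section \ref{sec:background} collects background on hyperquot schemes and on sheaves on a blowup. Section \ref{sec:triangular} introduces triangular modules and proves Theorem \ref{B}. In Section \ref{sec:proofs} we prove Theorem \ref{C}, encode point configurations, and deduce Theorem \ref{A}.

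\begin{conventions}
The letter $\Bbbk$ denotes an algebraically closed field of any characteristic. Properties of a point of a moduli space refer to a geometric point over it. We put $R=\Bbbk[[x,y]]$ and $\mm=(x,y)$, and $R_j$ is the space of forms of degree $j$. For an $R$-module $M$ of finite length, $|M|$ is its length, $\soc M=(0:_M\mm)$ its socle, and $M^\vee=\Hom_\Bbbk(M,\Bbbk)$ its dual. Its \emph{Hilbert function} is $t_j=\dim\mm^jM/\mm^{j+1}M$, extended by $0$ to $j<0$. Its \emph{Loewy length} is the least $\nu$ with $\mm^\nu M=0$.
\end{conventions}

\section{Hyperquot schemes and blowups: background}\label{sec:background}

\subsection{Hyperquot schemes}
Let $B$ be of finite type over $\BZ$, and let $S\to B$ be smooth and projective, with geometrically connected fibres of dimension $2$. We denote by $\Quot^{[l]}_{S/B}(\OO^N)$ the scheme of chains
\[
\OO^N=\CJ_0\supset\CJ_1\supset\cdots\supset\CJ_l
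\]
with flat quotients, in which all the $\CJ_i$ have rank $N$ on the fibres. It is closed in a fibre product of relative Quot schemes, hence locally of finite type.

Passing to the total space of a vector bundle, a flag bundle, or a torsor under a parabolic subgroup of $\mathrm{GL}_n$ does not change the class of a point under $\approx$. We use this freely.

\begin{lemma}\label{lem:rank}
Let $z\in\Quot^{\bn}_{\BA^2}(\OO^N)$, with $n=n_l\geqslant2$. Then $z$ is equivalent under $\approx$ to a point of the scheme $C(\mathfrak p)$ of commuting pairs in a parabolic subalgebra $\mathfrak p\subset\mathfrak{gl}_n$. For every $N'\geqslant1$, it is also equivalent to a point of some $\Quot^{\bn'}_{\BA^2}(\OO^{N'})$.
\end{lemma}

\begin{proof}
The module $M=\OO^N/\CJ_l$ carries the flag $\CJ_\bullet/\CJ_l$. The torsor of bases of $M$ adapted to this flag is the open subscheme of $C(\mathfrak p)\times(\BA^n)^N$ on which the $N$ vectors generate the module. This proves the first claim.

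Let $(\sx,\sy)\in C(\mathfrak p)$ define the flagged module $M$. Given $n\times(n-1)$ matrices $C_1,C_2$, view
\[
\Phi=(x-\sx)C_1+(y-\sy)C_2
\]
as a map $\OO(-1)^{n-1}\to\OO^n$ on $\BP^2$. These are exactly the linear matrices killed by the tautological surjection $\OO^n\to M$. At a point outside the support of $M$, the value of $\Phi$ is an arbitrary matrix. So for general $C_1,C_2$ the rank of $\Phi$ drops only on a finite subset of $\BA^2$. Let $W$ be the open set of quadruples $(\sx,\sy,C_1,C_2)$ with this property. On $W$, the Hilbert--Burch theorem identifies $\coker\Phi$ with $I_0(n-1)$, where $I_0$ is the ideal of maximal minors. Pulling back the flag along $I_0\twoheadrightarrow M$ gives ideals $I_0\supset\cdots\supset I_l$.

Conversely, consider the open subset of the nested Hilbert scheme on which $I_0$ has colength $\binom n2$, one has $\HH^0(I_0(n-2))=0$, and $\HH^0(I_0(n-1))\to I_0/I_l$ is bijective. There $I_0(n-1)$ has a linear resolution of the above shape. An adapted basis of $I_0/I_l$ and a basis of the linear syzygies determine a point of $W$, and the first basis is a scalar multiple of the vector of signed minors of $\Phi$. The torsor of such pairs of bases is therefore $W\times\mathbb G_m$. This settles $N'=1$.

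Finally, the open subset of $\Quot^{\bn'}_{\BA^2}(\OO^{N'})$ on which the first summand generates the largest quotient is a vector bundle over $\Hilb^{\bn'}(\BA^2)$.
\end{proof}

\subsection{Sheaves on a blowup}\label{sec:blowup}
Let $Y\to\Spec R$ be the blowup of the closed point, with exceptional curve $E\cong\BP^1$. Put $\OO(1)=\OO(-E)$. Then $\HH^0(\OO(j))=\mm^{\max(j,0)}$, and $\HH^1(\OO(j))=0$ for $j\geqslant-1$.

Let $\CJ$ be a torsion-free sheaf of rank $N\geqslant 1$ on $Y$, and put
\[
\CG=\CJ|_E,\qquad K_s=\HH^0(Y,\CJ(s)).
\]
The sheaf $\CG$ may have torsion. Fix $r$ with $\HH^1(\CG(r-1))=0$. By the theorem on formal functions and Castelnuovo--Mumford regularity, for $s\geqslant r$ the sheaf $\CJ(s)$ is globally generated, and
\begin{equation}\label{eq:regular}
\HH^1(\CJ(s))=0,\qquad K_{s+1}=\mm K_s,\qquad K_s/K_{s+1}=\HH^0(\CG(s)).
\end{equation}
A bar denotes the restriction of a section to $E$.

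\begin{definition}
Let $d\geqslant1$. A tuple $u\in K_r^{N+h}$ is \emph{$d$-balanced} if the map $R_{d-1}^{N+h}\to\HH^0(\CG(r+d-1))$ defined by $\bar u$ is bijective.
\end{definition}

\begin{lemma}\label{lem:balanced}
If $u$ is $d$-balanced, it defines an exact sequence
\begin{equation}\label{eq:resolution}
0\longrightarrow\OO(-d)^h\xrightarrow{\ \Phi\ }\OO^{N+h}\xrightarrow{\ u\ }\CJ(r)\longrightarrow0.
\end{equation}
The submodule $I\subset K_r$ generated by $u$ is the cokernel of the matrix $\Phi$, whose entries lie in $\mm^d$. Moreover $\mm^{d-1}I=K_{r+d-1}$, and $I\cap K_{r+j}=\mm^jI$ for $0\leqslant j\leqslant d$.
\end{lemma}

\begin{proof}
Since $\CG(r+d-1)$ is globally generated, $\bar u$ is surjective, and hence so is $u$. The kernel of $u$ is locally free, and it restricts to $\ker\bar u$ because $\CJ$ is torsion-free. The bundle $(\ker\bar u)(d-1)$ has no cohomology, so $\ker\bar u\cong\OO_E(-d)^h$. This isomorphism lifts to $Y$, since $\HH^1(\OO_E(j))=0$ for $j\geqslant1$. Taking sections of \eqref{eq:resolution} and of its twist by $d-1$ gives the next two claims. The last one holds because $R_j^{N+h}\to\HH^0(\CG(r+j))$ is injective for $j<d$.
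\end{proof}

\begin{lemma}\label{lem:existence}
Suppose that $\CG(r)$ has degree $hd$, and that its torsion has length at most $\min(h,d)$. Then a general $u\in K_r^{N+h}$ is $d$-balanced.
\end{lemma}

\begin{proof}
Each line bundle summand of $\CG(r)$ is an extension of $\OO_D$ by $\OO_E$, for a reduced divisor $D$. Choose these divisors disjoint from each other and from the torsion. Scaling the extension classes to zero degenerates $\CG(r)$ to $\OO_E^N\oplus\mathcal T$, with $\mathcal T$ of length $hd$. By our assumptions, $\mathcal T$ is a direct sum of $h$ cyclic sheaves of length $d$. One generator for each of the $N+h$ summands gives a tuple with the required bijectivity. Sections extend along the degeneration because $\HH^1$ vanishes, and bijectivity is an open condition.
\end{proof}

\section{Triangular modules}\label{sec:triangular}

\subsection{Narrow modules}
Let $M$ be an $R$-module of finite length. For general linear forms $\ell_1,\ell_2,\ldots$ put
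\[
\lambda_j(M)=|\ell_1\cdots\ell_{j-1}M|-|\ell_1\cdots\ell_jM|
=\dim\ker\bigl(\ell_j\text{ on }\ell_1\cdots\ell_{j-1}M\bigr).
\]
The second expression shows that $\lambda(M)$ is a partition of $|M|$. Products of $j$ general linear forms span $R_j$, so the number of parts is the Loewy length of $M$.

We call $M$ \emph{$a$-narrow} if $\dim M/\mm M\leqslant a$ and $\dim\soc M\leqslant a$. In that case $fM$ is $a$-narrow for every $f\in R$, since it is both a quotient and a submodule of $M$. Also, $M$ and $M^\vee$ are quotients of $R^a$, so
\begin{equation}\label{eq:ends}
|M/\mm^iM|\leqslant a\binom{i+1}2,\qquad|(0:_M\mm^i)|\leqslant a\binom{i+1}2.
\end{equation}

\begin{lemma}\label{lem:narrow}
Let $M$ be $a$-narrow, with $\lambda_1(M)\geqslant aw$ for an integer $w\geqslant1$. Then $|M|\geqslant aw^2$. If equality holds, then $\mm^{2w-1}M=0$.
\end{lemma}

\begin{proof}
Put $o=\lambda_1(M)$ and choose coordinates with $\dim\ker x=o$. The kernel of $x+sy$ on $M[s]$ is a saturated $\Bbbk[s]$-submodule of rank $o$, so it specialises onto $\ker x$ at $s=0$. Let $U\subset M$ be the span of the coefficients of its elements $\sum u_is^i$. It is a submodule containing $\ker x$. The relations $yu_i=-xu_{i+1}$ give $\mm U=xU$. Hence $\dim U/\mm U=o$.

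If $K\subset R^a$ has finite colength, its minimal resolution shows that $\dim\soc(R^a/K)=\dim K/\mm K-a$. Apply this to $(K:\mm)$, which surjects onto $\soc(R^a/K)$. It follows that in the socle series of a module with $a$ generators, the dimension of the layers drops by at most $a$ at each step.

Both $M/\mm U$ and $U^\vee$ are generated by $a$ elements and have socle of dimension at least $o$. Each therefore has length at least $wo-a\binom w2$, and
\[
|M|=|M/\mm U|+|U|-o\geqslant(2w-1)o-aw(w-1)\geqslant aw^2.
\]
If equality holds, both modules are killed by $\mm^w$, and $\soc(M/\mm U)=U/\mm U$. Then $\mm^{w-1}M\subset U$ and $\mm^wU=0$.
\end{proof}

\begin{definition}\label{def:triangular}
A module $M$ is \emph{triangular of type $(a,d)$} if it is $a$-narrow, has length $ad^2$, and satisfies $\mm^{2d-1}M=0$.
\end{definition}

For such a module, $\mm^dM\subset(0:_M\mm^{d-1})$. So \eqref{eq:ends} forces
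\[
M/\mm^dM\cong(R/\mm^d)^a,\qquad(\mm^dM)^\vee\cong(R/\mm^{d-1})^a.
\]
Its Hilbert function is thus $\tau=(a,2a,\ldots,da,\ldots,2a,a)$. Its socle has dimension $a$, so it is the cokernel of an $a\times2a$ matrix with entries in $\mm^d$.

Comparing lengths in $(R/\mm^{2d})^a$ shows that the cokernel of such a matrix is triangular exactly when its part of degree $d$ induces a bijection
\begin{equation}\label{eq:criterion}
R_{d-1}^{2a}\longrightarrow R_{2d-1}^a.
\end{equation}
Triangular modules of type $(a,d)$ therefore form an irreducible family. It contains $(R/(x^d,y^d))^a$. On this module, the sequence $x,y,x,y,\ldots$ lowers the length successively by the parts of
\[
\lambda^0=\bigl(ad,\ a(d-1),a(d-1),\ \ldots,\ a,a\bigr),
\]
which is the decreasing rearrangement of $\tau$. By semicontinuity, if $M$ is a general triangular module or its associated graded module, then
\begin{equation}\label{eq:dominance}
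\lambda_1(M)+\cdots+\lambda_j(M)\leqslant\lambda^0_1+\cdots+\lambda^0_j\qquad\text{for all }j.
\end{equation}

\subsection{Two dimension estimates}

\begin{lemma}\label{lem:flags}
Let $M$ be a finite-dimensional $\Bbbk[x,y]$-module, killed by a product $f_1\cdots f_\nu$ of polynomials. Put $M_j=f_1\cdots f_jM$ and $c_j=\dim M_{j-1}/M_j$. The variety of complete flags of submodules of $M$ has dimension at most $\sum_j\binom{c_j}2$.
\end{lemma}

\begin{proof}
Let $L$ be the line of a flag, and let $j$ be such that $L\subset M_{j-1}$ and $L\not\subset M_j$. Then $f_jL\subset L\cap M_j=0$. So $L$ lies in the kernel of $f_j$ on $M_{j-1}$, and moves in dimension at most $c_j-1$. Passing to $M/L$ lowers $c_j$ by one and leaves the other $c_i$ unchanged. Now use induction.
\end{proof}

For a Hilbert function $t$, put $\kappa(t)=\frac12\sum_{j\in\BZ}(t_j-t_{j-1})^2$. In particular $\kappa(\tau)=a^2d$.

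\begin{lemma}\label{lem:strata}
The pairs of commuting nilpotent $n\times n$ matrices which define a module with Hilbert function $t$ form a set which is empty or of pure dimension $n^2-\kappa(t)$.
\end{lemma}

\begin{proof}
Fix a grading $\Bbbk^n=\bigoplus V_j$ with $\dim V_j=t_j$, and let $\fg_i$ be the space of endomorphisms of degree $i$. The pairs with $\mm^jM=V_{\geqslant j}$ for all $j$ form an open subset of the zero fibre of the commutator $\fg_{\geqslant1}^2\to\fg_{\geqslant2}$.

The differential of this map is surjective at such a pair. Indeed, it suffices to check this on associated graded spaces. There the cokernel is dual, under the trace form, to the space of module endomorphisms of $\operatorname{gr}M$ of degree at most $-2$. These vanish, since $\operatorname{gr}M$ is generated in degree $0$.

Letting the filtration vary, we obtain the dimension
\[
3\dim\fg_{\geqslant1}-\dim\fg_{\geqslant2}=n^2-\dim\fg_0+\dim\fg_1=n^2-\kappa(t).\qedhere
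\]
\end{proof}

\subsection{Rigidity of general flags}
Put $n=ad^2$. Let $\FX$ be the $\BZ$-scheme of triples $(\sx,\sy,F)$, where $\sx,\sy$ are commuting $n\times n$ matrices and $F$ is a complete flag preserved by both. Let $\FT\subset\FX$ be the set of points at which the module is supported at a single point, is triangular of type $(a,d)$ there, and $F$ refines its adic filtration.

The set $\FT$ is locally closed. Indeed, it is an open condition that all local summands be $a$-narrow. Within this open set, $\FT$ is defined by asking that $\sx$ and $\sy$ each act by a single scalar on the graded space of the subflag of $F$ of type $\tau$.

Each geometric fibre of $\FT\to\Spec\BZ$ is irreducible. By Lemma \ref{lem:strata}, its dimension is
\begin{equation}\label{eq:dimT}
n^2+2-a^2d+\sum_j\binom{\lambda^0_j}2.
\end{equation}

\begin{theorem}\label{thm:rigid}
For each $a$ there is an integer $d(a)$ such that, for $d\geqslant d(a)$, the interior of $\FT$ in $\FX$ is dense in every fibre of $\FT\to\Spec\BZ$.
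\end{theorem}

\begin{proof}
Let $\eta$ be the generic point of a fibre of $\FT$. Let $\xi$ be the generic point of an irreducible component of $\FX$ containing $\eta$. Since $\FT$ is locally closed, it suffices to show that $\xi\in\FT$.

Choose a discrete valuation ring $A$ and a map $\Spec A\to\FX$ sending the generic point to $\xi$ and the closed point to $\eta$. Let $M$ be the module at $\xi$, and let $b$ be the number of points in its support. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $d\to\infty$ with $a$ fixed. They are uniform in all other data, including the characteristic.

\smallskip
\emph{Step I: the basic inequality.} Let $\lambda$ be the partition of $n$ obtained by collecting the parts of $\lambda(M_p)$ for all local summands $M_p$ of $M$. Put
\[
\sigma_j=\sum_{i\leqslant j}(\lambda_i^0-\lambda_i),\qquad
\Delta=\sum_j\binom{\lambda_j^0}2-\sum_j\binom{\lambda_j}2.
\]
The points of the support of $M$ are given by diagonal entries of $\sx$ and $\sy$. So they are defined over $A$, and they specialise to the support point at $\eta$. Take $j$ general linear forms at that point, and lift each of them to a form through any prescribed point of the support of $M$. Semicontinuity of the rank of their product, together with \eqref{eq:dominance}, gives $\sigma_j\geqslant0$. Summation by parts now yields
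\begin{equation}\label{eq:lower}
\Delta=\frac12\sum_j\sigma_j(\lambda^0_j-\lambda^0_{j+1}+\lambda_j-\lambda_{j+1})\geqslant\frac a2\sum_{i=0}^{d-1}\sigma_{2i+1}.
\end{equation}

The transcendence degree of $\xi$ over its prime field is at least \eqref{eq:dimT}. This holds in mixed characteristic too, since the closure of $\xi$ is then flat over $\BZ$. On the other hand, let $t$ be the Hilbert function of any one summand $M_p$. By Lemmas \ref{lem:flags} and \ref{lem:strata}, the transcendence degree is at most $n^2+2b-\kappa(t)+\sum_j\binom{\lambda_j}2$. Hence
\begin{equation}\label{eq:upper}
\Delta\leqslant a^2d+2b-\kappa(t).
\end{equation}

\smallskip
\emph{Step II: $\Delta=o(d)$.} Let $\nu\geqslant b$ be the number of parts of $\lambda$, and put $e=\max(ad-\lambda_1,\nu-2d)\geqslant0$. For $0\leqslant i<d$, comparing the first parts and the last parts of $\lambda$ and $\lambda^0$ gives
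\[
\sigma_{2i+1}\geqslant(ad-\lambda_1)-ai(i+1),\qquad
\sigma_{2d-1-2i}\geqslant(\nu-2d)-ai(i+1).
\]
Sum one of these inequalities over $i<c=\lfloor d^{1/3}\rfloor$. By \eqref{eq:lower} and \eqref{eq:upper},
\[
\tfrac a2(ce-ac^3)\leqslant a^2d+4d+2e.
\]
Thus $e=O(d^{2/3})$.

Let $M'$ be a local summand with $\lambda_1(M')=\lambda_1=ad-o(d)$. By Lemma \ref{lem:narrow}, $|M'|=ad^2-o(d^2)$. The other summands therefore have length $o(d^2)$. By the same lemma, all the parts they contribute to $\lambda$ are $o(d)$.

By \eqref{eq:ends}, the Loewy length $\nu'$ of $M'$ is at least $2d-o(d)$. Since $\nu'+b-1\leqslant\nu\leqslant2d+e$, we obtain
\[
b=o(d),\qquad\nu'=2d+o(d).
\]

Let $t$ be the Hilbert function of $M'$, and fix $0<\varepsilon<1$. By \eqref{eq:ends}, the sum of the $t_j$ with $|j-d|>\varepsilon d$ is at most $a(1-\varepsilon)^2d^2+o(d^2)$. Averaging over the remaining indices gives $\max t\geqslant ad(1-\varepsilon/2)-o(d)$. As $\varepsilon$ is arbitrary, $\max t\geqslant ad-o(d)$. The Cauchy--Schwarz inequality then gives
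\[
\kappa(t)\geqslant\frac{(2\max t)^2}{2(\nu'+1)}\geqslant a^2d-o(d).
\]
So $\Delta=o(d)$ by \eqref{eq:upper}.

\smallskip
\emph{Step III: $M$ is triangular.} By \eqref{eq:lower}, only $o(d)$ of the integers $\sigma_1,\sigma_3,\ldots,\sigma_{2d-1}$ are nonzero. For large $d$ there is therefore an integer $w$, with $d/2\leqslant w<d$, such that $\sigma_{j-1}=\sigma_{j+1}=0$ for $j=2(d-w)$.

We have $\lambda^0_j=\lambda^0_{j+1}=aw$. The conditions $\sigma_j\geqslant0$ and $\lambda_j\geqslant\lambda_{j+1}$ then force $\lambda_j=\lambda_{j+1}=aw$ and $\sigma_j=0$. The first $j+1$ parts of $\lambda$ are at least $ad/2$, so they all come from $M'$. For general linear forms, the $a$-narrow module $M''=\ell_1\cdots\ell_jM'$ thus satisfies
\[
\lambda_1(M'')=aw,\qquad|M''|=aw^2-(n-|M'|).
\]
By Lemma \ref{lem:narrow}, $M'=M$ and $\mm^{2w-1}M''=0$. The products $\ell_1\cdots\ell_j$ generate $\mm^j$, so $\mm^{2d-1}M=0$. Hence $M$ is triangular.

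\smallskip
\emph{Step IV: the flag.} Translate the support to the origin. The two fibres over $A$ have the same Hilbert function, so the $\mm$-adic filtration of $A^n$ consists of direct summands. Split it by a grading, and use the notation of the proof of Lemma \ref{lem:strata}. Then $\sx,\sy\in\fg_{\geqslant1}$. The flag is uniquely of the form $gF'$, where $F'$ refines the filtration and $g=1+\sum_{i\geqslant1}g_{-i}$, with $g_{-i}\in\fg_{-i}$ vanishing at the closed point.

Suppose that $g\neq1$. After a ramified extension of $A$, choose $s$ in its maximal ideal so that the matrices $s^{-i}g_{-i}$ are integral and do not all vanish at the closed point. Conjugate by the operator acting as $s^j$ on $V_j$, which fixes $F'$. Then divide $\sx,\sy$ by $s$ and pass to the closed point. We obtain a flag of submodules $g_0F_\eta$ of the graded module $\operatorname{gr}M_\eta$, with $g_0\neq1$. The grading moves $g_0$ in a one-parameter family with the same property.

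Now $F_\eta$ is generic among the refinements of the filtration of $M_\eta$. So the flags of submodules of $\operatorname{gr}M_\eta$ form a variety of dimension greater than $\sum_j\binom{\lambda_j^0}2$. This contradicts Lemma \ref{lem:flags} and \eqref{eq:dominance}. Hence $g=1$ and $\xi\in\FT$.
\end{proof}

\section{Proof of Theorems \ref{C} and \ref{A}}\label{sec:proofs}

\subsection{Triangular modules attached to a sheaf}
We use the notation of Section \ref{sec:blowup}. Theorem \ref{thm:rigid} applies only to \emph{general} triangular modules. We show that these can be obtained from any sheaf $\CJ$, however special. Note that $\Ext^1_Y(\CJ,\CJ)$ has finite dimension, since $\CJ$ is locally free off $E$.

\begin{lemma}\label{lem:dominant}
Let $a=N+h$, and keep the assumptions of Lemma \ref{lem:existence}. Then general tuples $u\in K_r^a$ and $v\in K_{r+d}^{N+a}$ are $d$-balanced. Whenever they are, the modules $I^+$ and $I^-$ which they generate satisfy
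\[
K_{r+2d-1}\subset I^-\subset K_{r+d}=\mm^dI^+,
\]
and $I^+/I^-$ is triangular of type $(a,d)$. If $h\geqslant\dim\Ext^1_Y(\CJ,\CJ)$, then a general triangular module of type $(a,d)$ arises in this way.
\end{lemma}

\begin{proof}
The sheaf $\CG(r+d)$ has degree $ad$, so Lemma \ref{lem:existence} applies to both tuples. The inclusions follow from Lemma \ref{lem:balanced}.

Write $v=u\Psi$, where $\Psi$ has entries in $\mm^d$. Then $I^+/I^-$ is the cokernel of the $a\times2a$ matrix $(\Phi\mid\Psi)$, with $\Phi$ as in \eqref{eq:resolution}. The surjection $R^a_{2d-1}\to\HH^0(\CG(r+2d-1))$ has kernel $\bar\Phi R^h_{d-1}$, and $v$ is balanced. So \eqref{eq:criterion} is bijective, and the cokernel is triangular.

For the last claim, take matrices modulo $\mm^{2d}$ and sections modulo $K_{r+2d}$. This does not affect the modules in question. Let $Z$ be the variety of pairs $(u,\Phi)$ in which $u$ is balanced, $\Phi$ is an $a\times h$ matrix over $\mm^d$, and $u\Phi=0$. It is a vector bundle over the set of balanced tuples, because $u\colon\mm^dR^a\to K_{r+d}$ is surjective. At a general point of $Z$, the matrix $\Phi$ lifts to a presentation of $I^+$, because $K_{r+2d}=\mm^{2d}I^+$.

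Column operations do not change a cokernel. So it suffices to show that the map
\[
\bigl((u,\Phi),\Psi,C\bigr)\longmapsto(\Phi+\Psi C\mid\Psi)
\]
dominates the space of $a\times2a$ matrices over $\mm^d$. Here $C$ is an $(N+a)\times h$ matrix over $R$.

The tangent space to $Z$ is defined by $\dot u\Phi+u\dot\Phi=0$. Hence the differential at $C=0$ is surjective as soon as
\begin{equation}\label{eq:tangent}
K_{r+d}^h=K_r^a\Phi+(I^-)^h.
\end{equation}
By \eqref{eq:regular} and \eqref{eq:resolution}, the quotient $K_{r+d}^h/K_r^a\Phi$ is $\Ext^1_Y(\CJ,\CJ)$. It is spanned by at most $h$ vectors, each having a single nonzero entry. Condition \eqref{eq:tangent} holds if $v$ contains these entries, and therefore it holds for general $v$.
\end{proof}

\subsection{Blowing down}
Let $S'\to B'=S$ be the family of one-point blowups of $S\to B$.

\begin{theorem}\label{thm:blowdown}
Let $z'$ be a point of $Q'=\Quot^{[l]}_{S'/B'}(\OO^N)$, lying over $p\in S$. There are an integer $l'$ and a point $z$ of $Q=\Quot^{[l']}_{S/B}(\OO^N)$ such that $(Q',z')\approx(Q,z)$. Over a common field extension, the last members of the chains $z'$ and $z$ agree away from $p$.
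\end{theorem}

\begin{proof}
We construct a tower of vector bundles and flag bundles $W\to Q'_\red$, and a map from an open part of it to $Q$. We then show that, near a suitable point, $W$ is also a vector bundle over $Q_\red$.

\smallskip
\emph{Step I: numerical choices.} Let $\OO^N=\CJ_0\supset\cdots\supset\CJ_l$ be the chain at $z'$. Choose \'etale coordinates $x,y$ on $S/B$ near $p$, so that Section \ref{sec:blowup} applies. Put $\CG_i=\CJ_i|_E$. Choose a prime $h>2N$ which exceeds the length of the torsion of each $\CG_i$, and the dimensions of all the spaces
\[
\Ext^1_Y(\CJ_i,\CJ_i),\qquad\Hom(\CG_{i+1},\CG_i(-1)).
\]
Put $a=N+h$. We want integers $r_i$ and $d_i$, for $0\leqslant i\leqslant l$, with
\begin{equation}\label{eq:numerics}
hd_i=Nr_i+\deg\CG_i,\qquad r_{i+1}=r_i+2d_i-1.
\end{equation}
These exist, with $r_0$ arbitrarily large. Indeed, adding $ch^i$ to $r_0$ preserves the integrality of $d_0,\ldots,d_{i-1}$ and adds $c(h+2N)^i$ to $r_i$. So $c$ can be chosen to make $d_i$ an integer.

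Take $r_0$ so large that Serre vanishing, Theorem \ref{thm:rigid} and Lemma \ref{lem:dominant} apply for every $i$, and that $r_0$ exceeds the constant $c_0$ of Step IV. That constant depends only on $z'$.

\smallskip
\emph{Step II: the map to $Q$.} We work over a neighbourhood of $z'$ in $Q'_\red$. For $s\geqslant r_0$, let $K^i_s\subset\OO^N$ be the pushforward of $\CJ_i(s)$ along the blowup. It has flat quotient and commutes with base change. Consider the vector bundle of tuples
\[
u_i\in(K^i_{r_i}/K^i_{r_i+2d_i})^a,\qquad
v_i\in(K^i_{r_i+d_i}/K^i_{r_i+2d_i})^{N+a}\qquad(0\leqslant i\leqslant l),
\]
and its open subset on which $u_i$ and $v_i$ are $d_i$-balanced. Let $I_i^+$ and $I_i^-$ be the subsheaves generated by $K^i_{r_i+2d_i}$ together with $u_i$ and $v_i$ respectively. They have constant colength in $K^i_{r_i}$ and the base is reduced, so their quotients are flat.

By \eqref{eq:numerics} and Lemma \ref{lem:dominant}, $I_{i+1}^+\subset K^i_{r_i+2d_i-1}\subset I_i^-$. We thus have a chain
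\begin{equation}\label{eq:chain}
\OO^N\supset I_0^+\supset I_0^-\supset I_1^+\supset I_1^-\supset\cdots\supset I_l^+\supset I_l^-
\end{equation}
in which each $M_i=I_i^+/I_i^-$ is triangular of type $(a,d_i)$. Let $W$ be the bundle of complete flags refining the adic filtrations of all the $M_i$. Inserting these flags into \eqref{eq:chain} defines a morphism $f\colon W\to Q$.

Let $w$ be the generic point of the fibre of $W$ over $z'$, and put $z=f(w)$. The last claim of the theorem is clear. The point $w$ has the following two properties.
\begin{itemize}
\item[(i)] Each flagged module $M_i$ lies in the interior of $\FT$.
\item[(ii)] For $i<l$, no nonzero map $\psi\colon\CG_{i+1}(r_{i+1})\to\CG_i(r_{i+1}-1)$ sends all entries of $\bar u_{i+1}$ into the span $R_{d_i-2}\bar v_i$.
\end{itemize}
Property (i) follows from Lemma \ref{lem:dominant} and Theorem \ref{thm:rigid}. For (ii), use the sequence
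\[
0\to\OO_E(-2)^a\to\OO_E(d_i-2)^{N+a}\xrightarrow{\ \bar v_i\ }\CG_i(r_{i+1}-1)\to0.
\]
Suppose that $\psi$ sends \emph{all} global sections into $R_{d_i-2}\bar v_i$. By Serre duality, the pullback of this extension along $\psi$ splits, so $\psi$ lifts to $\OO_E(d_i-2)^{N+a}$. But $\CG_{i+1}(r_{i+1}-d_i+1)$ is globally generated, so $\psi=0$. Hence each further general section cuts down the space of maps $\psi$ in (ii), as long as this space is nonzero. Since $a>\dim\Hom(\CG_{i+1},\CG_i(-1))$, property (ii) follows.

\smallskip
\emph{Step III: recovering the sheaves.} Let $U$ be an open neighbourhood of $z$ in $Q_\red$. We shrink it whenever necessary. Denote again by $I_i^\pm$ and $M_i$ the corresponding universal sheaves over $U$.

The length one subquotients of $M_i$ define sections $U\to S$, which all take the value $p$ at $z$. By (i), they have the same \'etale coordinates near $z$. So they coincide with a single section $p_i$. Moreover, on every fibre $M_i$ is triangular at $p_i$, and its flag refines the adic filtration.

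Near $p_i$, lift the minimal resolution of $I_i^+$ from the fibre over $z$:
\[
0\to\OO^h\xrightarrow{\ \Phi\ }\OO^a\xrightarrow{\ u_i\ }I_i^+\to0.
\]
On each fibre, $I_i^+$ surjects onto $M_i/\mm^{d_i}M_i\cong(R/\mm^{d_i})^a$. So $\Phi$ has entries in $\mm^{d_i}$, and $I_i^-\subset\mm^{d_i}I_i^+$. Since $U$ is reduced, both statements hold over $U$, with $\mm$ the ideal of the section $p_i$.

On the blowup of $p_i$, the matrix $\Phi$ therefore defines a fibrewise injective map $\OO(-d_i)^h\to\OO^a$. Its cokernel glues with $I_i^+$ to a $U$-flat sheaf, which we denote by $\CJ_i(r_i)$. By Lemma \ref{lem:balanced}, this recovers the original $\CJ_i$ at $z$.

After shrinking $U$, the fibres of $\CJ_i$ are torsion-free, and $\HH^1(\CG_i(r_i-1))=0$ on each of them. In particular, $\CJ_i(r_i)$ is the subsheaf of $\OO^N$ generated by $I_i^+$. Lift also the generators $v_i$ of $I_i^-$ near $p_i$. Being balanced is an open condition. So is (ii), since the maps $\psi$ in question form a linear scheme over $U$ \cite[7.7.8]{EGA}. We may therefore assume that both hold throughout $U$.

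\smallskip
\emph{Step IV: recovering the inclusions.} We claim that, on every fibre,
\[
p_0=\cdots=p_l\qquad\text{and}\qquad\OO^N=\CJ_0\supset\cdots\supset\CJ_l.
\]
Near $z$, the sheaf $\CJ_0$ is locally free and trivial on $E$. So at $p_0$ the module of sections of $\CJ_0(r_0)$ is isomorphic to $\mm^{r_0}R^N$. It has finite colength in $R^N$, which is thus its double dual, and so it equals $\mm^{r_0}R^N$. Away from $p_0$, the sheaf $I_0^+$ is locally free and of finite colength in $\OO^N$. Hence $\CJ_0=\OO^N$.

Assume the claim up to the index $i$. We first show that $p_{i+1}=p_i$. For a subsheaf $I\subset\OO^N$ of rank $N$ on a smooth surface, the image of $\bigwedge^NI\to\OO$ is
\[
\mathfrak d(I)=\OO(-D)\cdot\Fitt_N(I),
\]
where $D$ is the divisor of $\OO^N/I$, cf.~\cite{BE}. This divisor varies flatly in families \cite{KM}.

For $I=I_{i+1}^+$, the divisor $D$ at $z$ does not depend on the choices of Step I. Away from $p_{i+1}$, we have $\Fitt_N(I)=\Fitt_N(\CJ_{i+1})$, and the ideal $\Fitt_N(\CJ_{i+1})$ at $z$ does not depend on those choices either. Apply semicontinuity of orders of vanishing, on the surface and on its blowup. We find a constant $c_0$, depending only on $z'$, with the following property: on the fibres near $z$, the ideal $\mathfrak d(I_{i+1}^+)$ has order at most $c_0$ at every point other than $p_{i+1}$.

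But $I_{i+1}^+\subset I_i^+\subset\mm_{p_i}^{r_i}\OO^N$ by induction. So the order at $p_i$ is at least $r_0>c_0$, and $p_i=p_{i+1}$.

Next, the entries of $u_{i+1}$ lie in $I_i^-\subset K^i_{r_i+d_i}$. Let $s\leqslant r_{i+1}$ be maximal such that they all lie in $K^i_s$. They generate $\CJ_{i+1}(r_{i+1})$, so this sheaf is contained in $\CJ_i(s)$.

Suppose that $s<r_{i+1}$. Then this inclusion restricts to a nonzero map $\CG_{i+1}(r_{i+1})\to\CG_i(s)$. Multiply it by $\ell^{\,r_{i+1}-1-s}$, where $\ell$ is a linear form which does not vanish on the support of the torsion of $\CG_i$. The resulting map $\psi$ is nonzero. By Lemma \ref{lem:balanced}, the entries of $\ell^{\,r_{i+1}-1-s}u_{i+1}$ lie in
\[
I_i^-\cap K^i_{r_i+2d_i-2}=\mm^{d_i-2}I_i^-.
\]
This contradicts (ii). So $s=r_{i+1}$, which means that $\CJ_{i+1}\subset\CJ_i$. The claim follows.

\smallskip
\emph{Step V: conclusion.} The vanishing of a map into a flat sheaf is a closed condition \cite[7.7.8]{EGA}. Since $U$ is reduced, the equalities and inclusions of Step IV hold over $U$. They define a morphism $g\colon U\to Q'_\red$. On $f^{-1}(U)$, the composite $g\circ f$ is the structure map of $W$, because $I_i^+$ generates $\CJ_i(r_i)$.

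Consider the vector bundle over $U$ of tuples
\[
u_i\in(I_i^+/K^i_{r_i+2d_i})^a,\qquad v_i\in(I_i^-/K^i_{r_i+2d_i})^{N+a},
\]
and let $W'$ be its open subset on which they are balanced. Such tuples generate $I_i^\pm$ at $p_i$, since the colength of the module generated by a balanced tuple does not depend on the tuple. Thus $f$ and $g$ induce mutually inverse morphisms between $f^{-1}(U)$ and $W'$. Therefore $(Q',z')\approx(W,w)\approx(Q,z)$.
\end{proof}

\subsection{Point configurations}
Let $\mathsf M$ be a simple matroid of rank $3$ on $\{1,\ldots,m\}$. Its \emph{realisation space} $\mathsf R\subset(\BP^2_\BZ)^m$ parametrises $m$ distinct points whose collinear triples are exactly the dependent triples of $\mathsf M$.

We use Mn\"ev's theorem in the following form \cite[Thm.~I.14]{Lafforgue}, see also \cite{LV}. For every affine scheme $X$ of finite type over $\BZ$, there is such a matroid, containing four points in general position, for which $\mathsf R/\mathrm{PGL}_3$ is an open subscheme of some $X\times\BA^e$ surjecting onto $X$. The four points trivialise the $\mathrm{PGL}_3$-torsor. So every pointed scheme of finite type over $\BZ$ is equivalent under $\approx$ to a point of a realisation space.

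Put $B_0=\Spec\BZ$ and $S_0=\BP^2$. Inductively, let $S_{j+1}\to B_{j+1}=S_j$ be the family of one-point blowups of $S_j\to B_j$.

\begin{prop}\label{prop:matroid}
Every point of $\mathsf R$ is equivalent under $\approx$ to a point of some $\Quot^{[l]}_{S_{2m+1}/B_{2m+1}}(\OO^3)$ whose quotients are supported over a single point of $\BA^2$.
\end{prop}

\begin{proof}
\emph{Step I: the surface.} Blow up a point $o\in\BA^2$. Then blow up distinct points $p_1,\ldots,p_m$ of its exceptional curve. Finally, for each $i$, blow up a point $q_i$ which lies on the exceptional curve of $p_i$ and on no other exceptional curve. These choices form a locally closed subscheme $T\subset B_{2m+1}$, which is covered by open subsets of an affine space over $\BZ$.

Denote the total exceptional classes by $E_o,E_{p_i},E_{q_i}$. The irreducible exceptional curves are
\[
C=E_o-\sum_iE_{p_i},\qquad D_i=E_{p_i}-E_{q_i},\qquad F_i=E_{q_i}.
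\]
Their self-intersections are $-m-1$, $-2$ and $-1$. The curve $D_i$ meets $C$ and $F_i$ once each, and there are no other intersections. We identify $C\cap D_i$ with $p_i\in C$.

\smallskip
\emph{Step II: the chain.} Let $\CE$ be a vector bundle and let $\Gamma$ be one of these curves. Let $\OO_\Gamma(e)^s$ be the quotient of $\CE|_\Gamma$ formed by its summands of least degree. We call the kernel of $\CE\to\OO_\Gamma(e)^s$ the \emph{canonical modification} of $\CE$ along $\Gamma$. Every surjection $\CE\to\OO_\Gamma(e)^s$ has this kernel. The construction commutes with twisting by line bundles.

View a point of $\mathsf R$ as a tuple of linear forms $\phi_1,\ldots,\phi_m$ on $\Bbbk^3$, each given up to scale. For $I\subset\{1,\ldots,m\}$, let $\CE_I\subset\OO^3$ be the bundle of sections on which $\phi_i$ vanishes along $F_i$ for all $i$, and also along $D_i$ for $i\in I$. Then
\[
\CE_I|_{D_i}\cong
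\begin{cases}\OO^2\oplus\OO(-1)&\text{if }i\notin I,\\ \OO^2\oplus\OO(1)&\text{if }i\in I.\end{cases}
\]
For $i\notin I$, canonical modification along $D_i$ therefore acts as a switch:
\begin{equation}\label{eq:switch}
\CE_I\ \longmapsto\ \CE_{I\cup\{i\}}\ \longmapsto\ \CE_I(-D_i).
\end{equation}

On the other hand, $\CE_I|_C$ is the kernel of $(\phi_i)_{i\in I}\colon\OO_C^3\to\bigoplus_{i\in I}\OO_{p_i}$. If $I$ is a triple of pairwise independent forms, computing the degree and the global sections gives
\begin{equation}\label{eq:test}
\CE_I|_C\cong
\begin{cases}\OO(-1)^3&\text{if the three forms are independent},\\ \OO\oplus\OO(-1)\oplus\OO(-2)&\text{otherwise.}\end{cases}
\end{equation}
In the second case, perform three canonical modifications along $C$. Each replaces a summand $\OO(e)$ by $\OO(e+m+1)$, which has positive degree. So the three quotients are $\OO_C(-2)$, $\OO_C(-1)$ and $\OO_C$. The bundle $\CE_I(-C)$ has only positive summands on $C$, so it maps to zero in each quotient. Comparing determinants, the result of the three modifications is $\CE_I(-C)$.

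We now define the chain.
\begin{itemize}
\item[(1)] Pass from $\OO^3$ to $\CE_\emptyset$ in $m$ steps, with quotients $\OO_{F_1},\ldots,\OO_{F_m}$.
\item[(2)] Modify canonically twice along each $D_i$, and then once along $C$.
\item[(3)] For each dependent triple $I$ of $\mathsf M$ in turn, modify canonically once along each $D_i$ with $i\in I$, then three times along $C$, and then once more along each $D_i$ with $i\in I$.
\end{itemize}
After (2), and after each round of (3), the bundle is a twist of $\CE_\emptyset$. All splitting types are constant on $T\times\mathsf R$. We thus obtain a morphism
\[
\iota\colon(T\times\mathsf R)_\red\longrightarrow\Quot^{[l]}_{S_{2m+1}/B_{2m+1}}(\OO^3)_\red.
\]

\smallskip
\emph{Step III: $\iota$ is a local isomorphism.} Let $U$ be a small reduced neighbourhood of a point in the image. At that point, each successive quotient of the chain has the form $\OO_\Gamma(e)^s$. On nearby fibres, the divisor of the corresponding quotient is effective of class $s\Gamma$. By (2), positive multiples of the classes $C$ and $D_i$ are therefore effective on these fibres.

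An effective divisor in such a class has degree $0$ over $\BP^2$. So it is a nonnegative combination of the irreducible exceptional curves, which are numerically independent. This is impossible if $q_i$ leaves the exceptional curve of $p_i$, or if $p_i$ leaves that of $o$. The remaining conditions defining $T$ are open. Hence $U$ maps to $T$.

Since $\Gamma$ is a smooth rational curve with $\Gamma^2<0$, we have $\Ext^1(\OO_\Gamma,\OO_\Gamma)=0$. After shrinking $U$, each successive quotient is therefore isomorphic to $\OO_\Gamma(e)^s$ over all of $U$. The steps in (1) then define forms $\phi_i\colon U\to\BP^2$. They remain pairwise distinct, and independent triples remain independent.

We follow the chain on a fibre. By \eqref{eq:switch} and induction, the steps in (2) and the steps along the $D_i$ are the canonical modifications. In the round of (3) attached to $I$, the first step along $C$ gives a surjection $\CE_I|_C\to\OO_C(-2)$. By \eqref{eq:test}, the triple $I$ is dependent, and the three steps along $C$ are canonical too.

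We have thus obtained a morphism $U\to(T\times\mathsf R)_\red$. It is inverse to $\iota$ on all field-valued points. As the schemes are reduced and separated, it is a local inverse of $\iota$.
\end{proof}

\subsection{Murphy's law}

\begin{theorem}\label{thm:murphy}
For every pointed scheme $(X,x)$ of finite type over $\BZ$ and every $N\geqslant1$, there are $\bn$ and $z$ such that $(X,x)\approx(\Quot^{\bn}_{\BA^2}(\OO^N),z)$.
\end{theorem}

\begin{proof}
By Mn\"ev's theorem and Proposition \ref{prop:matroid}, $(X,x)$ is equivalent to a point of a hyperquot scheme of $\OO^3$ on $S_{2m+1}/B_{2m+1}$, with quotients supported over a point $o\in\BA^2$. Apply Theorem \ref{thm:blowdown} successively $2m+1$ times. We obtain an equivalent point of a hyperquot scheme of $\OO^3$ on $\BP^2_\BZ$, with quotients supported at $o$. This is a point of some $\Quot^{\bn}_{\BA^2}(\OO^3)$. Lemma \ref{lem:rank} changes the rank from $3$ to $N$.
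\end{proof}

\begin{corollary}\label{cor:main}
The following statements hold.
\begin{itemize}
\item[(1)] Let $\Bbbk$ be $\overline\BQ$ or $\overline\BF_p$. Every integral $\Bbbk$-variety is stably birational to an irreducible component, with its reduced structure, of some $\Hilb^{\bn}(\BA^2_\Bbbk)$.
\item[(2)] For every prime $p$, some $\Hilb^{\bn}(\BA^2_\BZ)$ has an irreducible component supported in characteristic $p$. There is a flag of finite subschemes of $\BA^2_{\overline\BF_p}$ which lifts to no local ring in which $p$ is not nilpotent.
\end{itemize}
\end{corollary}

\begin{proof}
For (1), the variety is birational to a component of $X_\Bbbk$, for some integral scheme $X$ of finite type over $\BZ$ whose generic point has the characteristic of $\Bbbk$. Apply Theorem \ref{thm:murphy} at that generic point, with $N=1$, and change base to $\Bbbk$.

For (2), take $X=\Spec\BF_p$. We obtain a nonempty open subset of $\Hilb^{\bn}(\BA^2_\BZ)$ on which $p$ is nilpotent. Any component meeting it lies in characteristic $p$. A lift of one of its $\overline\BF_p$-points to a local ring factors through this open subset, so $p$ is nilpotent in that ring.
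\end{proof}

\end{document}
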